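\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsfonts,mathrsfs,enumerate}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{quest}[thm]{Question}

\newcommand{\bC}{\mathbf{C}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\SL}{\mathrm{SL}_2(\mathbf{R})}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sect}{\mathrm{Sect}}
\newcommand{\Euler}{\mathscr{E}}
\newcommand{\Pont}{\mathscr{P}}
\newcommand{\Ball}{\mathscr{D}}
\newcommand{\Ord}{\mathcal{O}}
\newcommand{\Half}{\mathcal{H}}
\newcommand{\Bbar}{\overline{B}}
\newcommand{\lra}{\longrightarrow}

\title[Flat sphere bundles over a fixed manifold]{Flat sphere bundles of arbitrary Euler number\\ over a fixed manifold}
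\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For each $n\geq 2$ we construct a closed $2n$-manifold over which smooth flat $S^{2n-1}$-bundles realise every integer as their Euler number. Hence no inequality of Milnor--Wood type holds for these spheres, even if the constant may depend on the base in an arbitrary way. For $n=2$ this settles the remaining half of a question of Ghys.

In the topological category we give an unbounded family by a formula, as requested by Monod and Nariman. It follows that one $4$-manifold carries flat bundles representing all of $H_4(\Homeo_\circ(S^3);\bZ)$. We also find flat $S^3$-bundles over the $4$-torus with non-zero Pontryagin number.
\end{abstract}

\maketitle

\section{Introduction}

A flat circle bundle over a closed oriented surface of genus $g\geq 1$ has Euler number at most $2g-2$ in absolute value (\cite{Milnor}, \cite{Wood}). This inequality contains two statements. The qualitative one is that a given base carries flat bundles with only finitely many Euler numbers. The quantitative one is that the bound is linear in the simplicial volume of the base, which amounts to the boundedness of the Euler class. Both remain true in all dimensions for sphere bundles with \emph{linear} holonomy; see \cite{Sullivan} and the discussion in \cite[\S1.3]{MN}.

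For general holonomy, vanishing theorems in bounded cohomology have recently been used against the quantitative statement. They leave the qualitative one untouched, since an unbounded class may well take only finitely many values on each given manifold. \emph{We show that the qualitative statement fails for every odd-dimensional sphere other than the circle.}

\subsection{Smooth flat bundles and Ghys's question}
The following two-part problem was raised by Ghys \cite[\S F.1]{Langevin}; see also \cite[Question~1.7]{MN}.

\begin{quest}\label{q:Ghys}
Fix a closed oriented $4$-manifold $M$. Do the Euler numbers of all homomorphisms $\pi_1(M)\to\Homeo_\circ(S^3)$ form a bounded set? Does the Euler class $\Euler\in H^4(\Homeo_\circ(S^3);\bR)$ have a bounded representative?
\end{quest}

Monod and Nariman \cite[Thm.~1.8]{MN} gave a negative answer to the second part, and Zhou \cite{Zhou} proved that the diffeomorphism groups of all spheres of dimension at least four are boundedly acyclic. These arguments give no control on the base. Examples over a given $4$-manifold are asked for in \cite[Question~7.7]{MN}.

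Some restrictions do exist. Hirsch and Thurston \cite{HT} showed that the Euler number is zero when $\pi_1(M)$ is amenable, and Maruyama \cite{Maruyama} has explained this by proving that $\Euler$ is \emph{weakly} bounded. Nevertheless the first part of Question~\ref{q:Ghys} also has a negative answer, even for $C^\infty$ holonomy.

\begin{thm}\label{thm:main}
For every $n\geq 2$ there is a closed connected oriented $2n$-manifold $M$ such that every integer is the Euler number of some homomorphism
\[
\pi_1(M)\lra\Diff_\circ(S^{2n-1}).
\]
\end{thm}

The closest earlier results concern classes of degree two. Calegari \cite{Calegari} obtained arbitrary Euler numbers for actions of a fixed surface group on the plane. Mann \cite{Mann} did the same for the class defined by the circle action on certain Seifert fibered $3$-manifolds. Like theirs, our examples rotate the orbits of a circle action by an angle that varies from orbit to orbit.

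Here is the strategy. A sequence of flat bundles over one base is the same thing as one flat bundle whose holonomy lies in an infinite \emph{product} of diffeomorphism groups. We construct a cycle in such a product. Its $k$th coordinate is built from a surface group acting on $S^3$ and from the $k$th power of a twist that commutes with it. This three-dimensional cycle has to be filled on both sides of the twisting region, for all $k$ at once.

One side is handled by uniform perfectness. On the other side, we first replace the cycle by one of compact support. For $k=1$ we then show that it bounds, by comparing two computations of the effect of a double covering; this is where the Mather--Thurston theorem enters. Finally we trade one twist of order $k$ for $k$ disjoint twists of order one. The last step is a variant of the displacement technique of \cite{BIP} and \cite{Kotschick}. The Mather--Thurston theorem was combined with circle actions by Nariman \cite{Nariman}, in a different way, to show that the powers of $\Euler$ do not vanish.

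\subsection{An explicit family}
The manifold in Theorem~\ref{thm:main} comes from an existence proof. For homeomorphisms we can be concrete. Write $a\mapsto\bar a$ for the Galois conjugation of $\bZ[\sqrt3]$ and consider the ring
\[
\Ord=\left\{\begin{pmatrix} a& b\\ -\bar b&\bar a\end{pmatrix} : a,b\in\bZ[\sqrt3]\right\}.
\]
Its elements of determinant one form a cocompact lattice in $\SL$. Let $\Lambda$ be a torsion-free subgroup of finite index in this lattice; it is the fundamental group of a closed surface $\Sigma$ of some genus $g\geq2$. We let $\Lambda$ act on the additive group $\Ord$ by left multiplication. For $k\in\bZ$ and $(\theta,u)\in\bR/\bZ\times\bR^2$, put
\begin{equation}\label{eq:formula}
\begin{aligned}
\rho_k(x)(\theta,u)&=\Big(\theta+\tfrac{k}{\sqrt3}\big(\det(u,x_2)+\tfrac12\det x\big),\ u+x_1\Big),\\
\rho_k(\gamma)(\theta,u)&=(\theta,\gamma u),
\end{aligned}
\end{equation}
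where $\gamma\in\Lambda$ and where $x\in\Ord$ has columns $x_1,x_2$. We view $\bR/\bZ\times\bR^2$ as the complement of a great circle in $S^3$.

\begin{thm}\label{thm:explicit}
The formulas \eqref{eq:formula} extend to homomorphisms
\[
\rho_k\colon\Ord\rtimes\Lambda\lra\Homeo_\circ(S^3).
\]
There is a closed connected oriented $4$-manifold $M$, with a homomorphism $\pi_1(M)\to\Ord\rtimes\Lambda$, over which $\rho_k$ has Euler number $8(g-1)k$ for all $k\in\bZ$.
\end{thm}

One can take for $M$ a submanifold of codimension two in the Kuga $4$-torus bundle over $\Sigma$. The theorem answers \cite[Question~7.7]{MN} and \cite[Question~3.11]{NY}. Its proof is short and does not depend on Theorem~\ref{thm:main}. The actions are real-analytic away from the great circle, but for $k\neq0$ they are not differentiable along it.

\subsection{The Pontryagin class}
The rational cohomology of $\Homeo_\circ(S^3)$ in degree four is spanned by $\Euler$ and by the Pontryagin class $\Pont_1$. The same construction handles the latter too.

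\begin{thm}\label{thm:universal}\leavevmode
\begin{enumerate}[(i)]
\item Every even integer is the Pontryagin number of some homomorphism $\bZ^4\to\Homeo_\circ(S^3)$.
\item There is a closed connected oriented $4$-manifold $X$ such that every class in $H_4(\Homeo_\circ(S^3);\bZ)$ is represented by a flat bundle over $X$.
\item Every oriented $S^3$-bundle over a closed oriented $4$-manifold is cobordant to a $C^0$-flat bundle whose base is a connected sum of $X$ with copies of $\pm\bC P^2$.
\end{enumerate}
\end{thm}

All the bases in (iii) have the same simplicial volume as $X$, so \cite[Question~3.13]{NY} has a positive answer. Part (i) has no smooth counterpart: Maruyama \cite{Maruyama} proved that Pontryagin classes of smooth flat sphere bundles are weakly bounded, and therefore vanish over tori. He asked what happens for homeomorphisms. By (i), the class $\Pont_1$ is not weakly bounded on $\Homeo_\circ(S^3)$.

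\section{Notation and background results}\label{sec:notation}

Homology and cohomology have rational coefficients unless others are indicated. Diffeomorphisms are of class $C^\infty$. Following \cite{MN}, we regard transformation groups as discrete and add a superscript $\tau$ when their usual topology is meant. The subscripts $\circ$ and $c$ refer to the identity component and to compact supports. We write $\bT=\bR/\bZ$.

In dimensions at least three, flat bundles over two manifolds define a flat bundle over their connected sum, and the homology classes that they represent add up. By Thom \cite{Thom}, every rational homology class of a space has a positive multiple that is represented by a closed oriented manifold. In degree four, every integral class is so represented.

\medskip

A \textbf{collared ball} is a manifold $D$ diffeomorphic to a closed ball, together with an outward pointing vector field $\nu$ defined near $\partial D$. We write $\Diff(D,\nu)$ for the group of orientation-preserving diffeomorphisms that preserve $\nu$ near $\partial D$. By the uniqueness of collars, this group can be identified with the group $\Ball_m$ obtained from the unit ball of $\bR^m$ and the radial field, where $m=\dim D$.

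The Euler class of $\Ball_m$ is by definition that of the action on the boundary sphere. It is also the Euler class of the vertical tangent bundle along any interior section of the ball bundle. Indeed, the complement of the section is fibre homotopy equivalent both to the boundary and to the unit sphere bundle of this vector bundle.

\begin{lem}\label{lem:product}
There is a homomorphism $\Ball_a\times\Ball_b\to\Ball_{a+b}$ under which $\Euler$ pulls back to $\Euler\times\Euler$.
\end{lem}

\begin{proof}
Fix a smooth convex function $h\colon[0,\infty)\to[0,\infty)$ that vanishes exactly on $[0,1]$. The convex body
\begin{equation}\label{eq:body}
D=\{(z,w)\in\bR^a\times\bR^b : h(|z|)+h(|w|)\leq1\}
\end{equation}
is a collared ball for the field $\nu=h'(|z|)\,\partial_{|z|}+h'(|w|)\,\partial_{|w|}$. Extend the elements of $\Ball_a$ and $\Ball_b$ to $\bR^a$ and $\bR^b$ by coning. The product action preserves $D$ and $\nu$. It also preserves the product of the two unit balls, and we compute the Euler class along a section with values in this product.
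\end{proof}

We shall use the following instance of the flattening trick of Muller and Tsuboi (see \cite{Tsuboi}).

\begin{lem}\label{lem:SL}
There is a smooth action of $\SL$ on $\bR^2$ in which each $\gamma$ is the linear map $\gamma$ near the origin, and is the map $ru\mapsto r\gamma u/|\gamma u|$ for $|u|=1$ and $r\geq1/2$.
\end{lem}

\begin{proof}
Conjugate the linear action by a radial diffeomorphism of $\bR^2$ onto the open disc of radius $1/2$. We choose it to be the identity near $0$ and to send a large radius $r$ to $1/2-\delta$, where $\delta=1/\log\log r$. In the coordinates $(\delta,u)$, the element $\gamma$ changes $\delta$ into
\[
\delta\Big/\Big(1+\delta\log\big(1+e^{-1/\delta}\log|\gamma u|\big)\Big).
\]
This is infinitely tangent to the identity at $\delta=0$. Hence the action extends smoothly by the stated formula.
\end{proof}

In particular $\SL$ maps to $\Ball_2$, and $\Euler$ pulls back to the Euler class of the standard linear representation. We denote that class by $e_2$. By Milnor \cite{Milnor}, it takes the value $\pm(g-1)$ on a cocompact surface group of genus $g$ in $\SL$.

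\begin{lem}\label{lem:weight}
Let $K$ be a group and $V$ a $\bQ[K]$-module. For $\lambda\in\bQ^\times$, let $\sigma_\lambda$ be the automorphism $(f,g)\mapsto(\lambda f,g)$ of $V\rtimes K$. There is a natural decomposition
\[
H_m(V\rtimes K)\cong\bigoplus_{w\geq0}H_{m-w}\big(K;\textstyle\bigwedge^w_\bQ V\big),
\]
and $\sigma_\lambda$ acts on the $w$th summand by $\lambda^w$.
\end{lem}

\begin{proof}
We have $H_w(V)=\bigwedge^w_\bQ V$. So $\sigma_2$ acts by distinct scalars on the rows of the Hochschild--Serre spectral sequence. The sequence therefore degenerates, and the eigenspaces of $\sigma_2$ split its filtration.
\end{proof}

Classes in the summand $H_{m-1}(K;V)$ are said to have \textbf{weight one}.

\begin{thm}\label{thm:classical}
For $m=2,3$, the group $\Diff_c(\bR^m)^\tau$ is contractible \textup{(\cite{Smale}, \cite{Hatcher})} and $\Diff_c(\bR^m)$ is perfect \textup{(\cite{Thurston})}. Every element of $\Diff_c(\bR^2)$ is a product of two commutators \textup{(\cite{BIP})}.\qed
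\end{thm}

For a group $G$ of diffeomorphisms, let $G_\bullet$ be the simplicial group of smooth maps $\Delta^q\to G$. When $G$ is defined by a condition on supports or on collars, we impose it uniformly over the simplex. The quotient $\Bbar G=G_\bullet/G$ classifies foliated products, and it depends only on the identity component of $G$. The covering $G_\bullet\to\Bbar G$ defines a natural map $\Bbar G\to BG$, which is a weak equivalence if $G_\bullet$ is contractible.

Let $Z_d$ be the homotopy fibre of the map $B\Gamma_d\to B\mathrm{GL}_d(\bR)$, where $B\Gamma_d$ classifies smooth Haefliger structures of codimension $d$. Haefliger \cite{Haefliger} proved that $Z_d$ is $d$-connected. For a $d$-manifold $U$ without boundary, the lifts of the tangent bundle to $B\Gamma_d$ are the sections of a bundle over $U$ with fibre $Z_d$. This bundle is natural for local diffeomorphisms, and the foliation by points gives it a natural section $s_0$. Let $\Sect_c(U)$ be the space of sections equal to $s_0$ outside a compact set.

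\begin{thm}[Mather--Thurston; \cite{Thurston}, \cite{Mather}]\label{thm:MT}
The map $\Bbar\Diff_c(U)\to\Sect_c(U)$ that sends a foliated product to its Haefliger structure is a homology isomorphism.\qed
\end{thm}

By its definition, this map commutes with pulling back along finite coverings.

\section{Homeomorphisms of the sphere \texorpdfstring{$S^3$}{S3}}\label{sec:homeo}

Let $J$ be the Lie group of all transformations
\[
(\theta,u)\longmapsto(\theta+\xi(u)+c,\ Au+v)
\]
of $\bT\times\bR^2$, where $A\in\SL$, $v\in\bR^2$, $c\in\bT$ and $\xi$ is a linear form. It acts on $\bC\times\bR^2$ by
\[
(z,w)\longmapsto\big(z\,e^{2\pi i(\xi(w/|z|)+c)},\ Aw+|z|v\big),
\]
where the first coordinate is understood to be $0$ when $z=0$. This action is jointly continuous and commutes with positive scalars. Thus $J$ acts on the sphere $S^3$ of rays. On the open subset $z\neq0$ we recover the original action, in the coordinates $\theta=\arg(z)/2\pi$ and $u=w/|z|$.

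The group $J^\tau$ deformation retracts onto the torus $T=\bT\times\SO(2)$, which acts linearly. Hence $H^\bullet(BJ^\tau;\bZ)=\bZ[e_1,e_2]$, where $e_1,e_2$ correspond to the two factors of $T$, and we have
\begin{equation}\label{eq:classes}
\Euler=e_1e_2,\qquad \Pont_1=e_1^2+e_2^2.
\end{equation}
The class $e_2$ is pulled back along $A\colon J\to\SL$. To describe $e_1$, let $\widetilde J$ be the group obtained by taking $\theta$ and $c$ in $\bR$. It is a central extension of $J$ by the group generated by the unit translation $\zeta$ in the variable $\theta$. Restricting to $T$, we see that the class of this extension is $\pm e_1$.

\begin{proof}[Proof of Theorem~\ref{thm:explicit}]
Write $a=a_0+a_1\sqrt3$ and $b=b_0+b_1\sqrt3$. The determinant on $\Ord$ is the quadratic form $a_0^2+b_0^2-3(a_1^2+b_1^2)$, which is anisotropic over $\bQ$ by descent modulo $3$. So $\Ord$ is an order in an indefinite division quaternion algebra. This justifies the cocompactness asserted in the introduction (see \cite[Ch.~5]{Katok}).

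For $x,y\in\Ord$, define
\[
\omega(x,y)=\frac{\det(x_1,y_2)-\det(y_1,x_2)}{2\sqrt3}.
\]
If $x$ and $y$ have first rows $(a,b)$ and $(c,d)$, then the numerator equals $(a\bar c-\bar ac)+(\bar bd-b\bar d)$. Hence
\[
\omega(x,y)=a_1c_0-a_0c_1+b_0d_1-b_1d_0.
\]
Thus $\omega$ is a unimodular alternating form on $\Ord\cong\bZ^4$. It is $\Lambda$-invariant by its definition.

Read the formulas \eqref{eq:formula} with $\theta\in\bR$, so that they define elements $\tilde\rho_k(x)$ and $\tilde\rho_k(\gamma)$ of $\widetilde J$. We have
\[
\det(x+y)-\det x-\det y=\det(x_1,y_2)+\det(y_1,x_2),
\]
and a direct computation gives
\[
\tilde\rho_k(x)\tilde\rho_k(y)=\tilde\rho_k(x+y)\,\zeta^{-k\omega(x,y)},\qquad
\tilde\rho_k(\gamma)\tilde\rho_k(x)\tilde\rho_k(\gamma)^{-1}=\tilde\rho_k(\gamma x).
\]
Therefore $\rho_k$ is a homomorphism from $\Pi=\Ord\rtimes\Lambda$ to $J$. Moreover $\rho_k^*e_1=k\eta$, where $\pm\eta\in H^2(\Pi;\bZ)$ is the class of the cocycle
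\[
\big((x,\gamma),(y,\delta)\big)\longmapsto\omega(x,\gamma y).
\]
The restriction of $\pm\eta$ to $\Ord$ is the alternating form $\omega(x,y)-\omega(y,x)=2\omega(x,y)$. So $\eta^2$ takes the value $\pm8$ on the torus $(\Ord\otimes\bR)/\Ord$.

The group $\Pi$ is the fundamental group of a closed oriented aspherical $6$-manifold $W$, namely the flat bundle over $\Sigma$ with this torus as fibre. The class $\rho_k^*e_2$ does not depend on $k$. It comes from $\Sigma$ and is Poincar\'e dual to $\pm(g-1)$ times the fibre. Hence $\langle\eta^2e_2,[W]\rangle=\pm8(g-1)$.

Let $M\subset W$ be the zero set of a transverse section of the complex line bundle with Chern class $\eta$. If it is disconnected, we replace it by the connected sum of its components. By \eqref{eq:classes},
\[
\langle\rho_k^*\Euler,[M]\rangle=\langle k\eta\,e_2\,\eta,[W]\rangle=\pm8(g-1)k.
\]
The sign is independent of $k$, and we orient $M$ so that it is positive.
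\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:universal}]
(i) Let $l\in\bZ$. Send a basis $\alpha_1,\alpha_2,\beta_1,\beta_2$ of $\bZ^4$ to $J$ as follows. The element $\alpha_i$ translates $u$ by the $i$th standard basis vector, $\beta_1$ adds $lu_1$ to $\theta$, and $\beta_2$ adds $u_2$ to $\theta$. In $\widetilde J$ we have $[\alpha_1,\beta_1]=\zeta^{\pm l}$ and $[\alpha_2,\beta_2]=\zeta^{\pm1}$, while all other pairs commute. We obtain a homomorphism $\bZ^4\to J$ for which
\[
e_1=\pm l\,\alpha_1^*\beta_1^*\pm\alpha_2^*\beta_2^*,\qquad e_2=0.
\]
Its Pontryagin number is $\pm2l$.

(ii) Thurston's theorem (\cite{Thurston}, \cite{McDuff}) and the Smale conjecture \cite{Hatcher} give
\[
H_4(\Homeo_\circ(S^3);\bZ)\cong H_4(B\SO(4);\bZ).
\]
This group is finitely generated of rank two, and it is detected rationally by $\Euler$ and $\Pont_1$.

Identify $H_4(BT;\bZ)$ with $\bZ^3$ by evaluating $(e_1^2,e_1e_2,e_2^2)$. Over the manifold $M$ of Theorem~\ref{thm:explicit} we have realised the triples $(k^2m,8(g-1)k,0)$, where $m$ is a fixed integer. Over the $4$-torus we have realised the triples $(2l,0,0)$. Using even $k$, we realise the whole subgroup $2\bZ\times16(g-1)\bZ\times0$ over the connected sum of these two manifolds. By \eqref{eq:classes}, its image in $H_4(B\SO(4);\bZ)$ has finite index.

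Represent each of the finitely many cosets by a flat bundle over a closed connected oriented $4$-manifold. Let $X$ be the connected sum of all these manifolds, of $M$ and of the torus. A given class is then realised over $X$, with trivial holonomy on the summands that are not needed.

(iii) For a connected space $Y$, the oriented bordism group $\Omega_4(Y)$ is identified with $\bZ\oplus H_4(Y;\bZ)$ by the signature and the fundamental class. So the claim follows from (ii), after adjusting the signature.
\end{proof}

\section{Twists over a half-space}\label{sec:half}

This section contains the local part of the proof of Theorem~\ref{thm:main}. Let $\Half=\bR^2\times[0,\infty)$, with coordinates $x=(x_1,x_2,x_3)$. We call a function on $\Half$ \textbf{collared} if it is independent of $x_3$ near the boundary. We call a diffeomorphism of $\Half$ or of $\bT\times\Half$ collared if, near the boundary, it is the product of a diffeomorphism of the boundary with the identity in $x_3$. We consider:
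\begin{itemize}
\item the vector space $V$ of compactly supported collared smooth functions on $\Half$;
\item the group $N$ of compactly supported collared diffeomorphisms of $\Half$;
\item the group $L$ of compactly supported collared diffeomorphisms of $\bT\times\Half$ that are isotopic to the identity through such diffeomorphisms.
\end{itemize}

\begin{lem}\label{lem:N}
The group $N$ is perfect, $N_\bullet$ is contractible, and $H_0(N;V)=0$.
\end{lem}

\begin{proof}
Restriction to the boundary gives a sequence
\[
1\lra\Diff_c(\bR^3)\lra N\lra\Diff_c(\bR^2)\lra1.
\]
A smooth simplex in $\Diff_c(\bR^2)$ can be deformed to the constant simplex at the identity. Spreading this deformation along $x_3$ lifts the simplex to $N$. Hence the sequence is exact, and so is the corresponding sequence of simplicial groups. The first two claims now follow from Theorem~\ref{thm:classical}.

Let $f\in V$. For small $\epsilon>0$, the map $g(x)=(x_1+\epsilon f(x),x_2,x_3)$ belongs to $N$. It preserves the support of $f$ and is the identity elsewhere. Choose $F\in V$ equal to $x_1/\epsilon$ on that support. Then $f=F\circ g-F$.
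\end{proof}

For each integer $k\geq1$ we have the twisting homomorphism
\[
\iota_k\colon V\rtimes N\lra L,\qquad \iota_k(f,g)(\theta,x)=\big(\theta+kf(gx),\ gx\big).
\]
All the $\iota_k$ agree on $N$, which we thus regard as a subgroup of $L$. The goal of the section is the following statement, in which the product is unrestricted.

\begin{thm}\label{thm:uniform}
The homomorphism $\iota=(\iota_k)_{k\geq1}\colon V\rtimes N\to\prod_{k\geq1}L$ annihilates all classes of weight one in $H_3(V\rtimes N)$.
\end{thm}

We begin with the first coordinate. Let $p(\theta,x)=(2\theta,x)$ be the double covering of $\bT\times\Half$. By lifting isotopies, we see that each $g\in L$ has a unique compactly supported lift $\ell(g)$ along $p$. This defines an endomorphism $\ell$ of $L$, and
\begin{equation}\label{eq:half}
\ell\circ\iota_1=\iota_1\circ\sigma_{1/2}.
\end{equation}
In the same way $\ell$ is defined on $\Diff_{c,\circ}(\bT\times\bR^m)$. So lifting divides the classes that interest us by two. We now show that it is unable to do so to a non-zero class.

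Call an endomorphism of a graded vector space \textbf{tame} if, in each degree, it is annihilated by a polynomial whose roots are among $1,2,4,8,\ldots$ Tameness passes to tensor products, subquotients and extensions. Hence it passes from the second page of a first quadrant spectral sequence to its abutment.

\begin{lem}\label{lem:tame}
The endomorphism induced by $\ell$ on $H_\bullet(\Bbar L)$ is tame.
\end{lem}

\begin{proof}
We first treat $\Bbar\Diff_c(U)$, where $U=\bT\times\bR^m$ and $m\geq1$. There $\ell$ pulls foliated products back along $p$. By Theorem~\ref{thm:MT}, it suffices to study $p^*$ on $\Sect_c(U)$.

Restricting sections to the hyperplane $\{0\}\times\bR^m$ gives a fibration
\[
\Omega^{m+1}Z_{m+1}\lra\Sect_c(U)\lra\Omega^mZ_{m+1}.
\]
Its base is simply connected and its fibre is connected, since $Z_{m+1}$ is $(m+1)$-connected. The covering $p$ fixes the hyperplane pointwise, so $p^*$ is a map of fibrations.

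On the base, $p^*$ is induced by the dilation of ratio $2$ in the variable $\theta$. Dilations preserve $s_0$, so letting the ratio vary from $1$ to $2$ shows that this map is homotopic to the identity. A point of the fibre is a based loop in the variable $\theta$, and $p^*$ runs through this loop twice. The fibre is a connected double loop space. Its rational homology is therefore free graded commutative on the primitive classes, and squaring multiplies a product of $j$ primitive classes by $2^j$. The Serre spectral sequence now shows that $p^*$ is tame.

We turn to $L$. Put $L'=\Diff_{c,\circ}(\bT\times\bR^2)$. As in the proof of Lemma~\ref{lem:N}, restriction to the boundary is a surjection $L_\bullet\to L'_\bullet$. The kernel of $L\to L'$ has identity component $K=\Diff_{c,\circ}(\bT\times\bR^3)$. We obtain a Kan fibration
\[
\Bbar K\lra\Bbar L\lra\Bbar L'
\]
on which $\ell$ acts. A loop in the base is a path from the identity in $L'$. Its monodromy is conjugation by the endpoint of any lift of this path to $L$. The lift can be supported in as thin a collar as we like, and then it commutes with all the diffeomorphisms appearing in a given cycle of $\Bbar K$. So the monodromy acts trivially on homology. The second page of the Serre spectral sequence is thus $H_\bullet(\Bbar L')\otimes H_\bullet(\Bbar K)$, on which $\ell$ is tame by the cases $m=2,3$ above.
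\end{proof}

\begin{prop}\label{prop:one}
The homomorphism $\iota_1$ annihilates all classes of weight one in $H_3(V\rtimes N)$.
\end{prop}

\begin{proof}
The simplicial group $(V\rtimes N)_\bullet$ is contractible by Lemma~\ref{lem:N}. So a class $y$ of weight one lifts uniquely to a class $\bar y\in H_3(\Bbar(V\rtimes N))$, and $\sigma_{1/2}$ sends $\bar y$ to $\bar y/2$. By \eqref{eq:half}, the class $(\iota_1)_*\bar y\in H_3(\Bbar L)$ is divided by two under $\ell$. It vanishes by Lemma~\ref{lem:tame}. Hence so does its image $(\iota_1)_*y$ in $H_3(L)$.
\end{proof}

It follows that each $\iota_k$ annihilates these classes. Theorem~\ref{thm:uniform} says more: the fillings can be chosen with one combinatorial type for all $k$.

\begin{proof}[Proof of Theorem~\ref{thm:uniform}]
Let $y$ have weight one. For a box $Q=(-R,R)^2\times[0,R)$, let $V_Q$, $N_Q$ and $L_Q$ consist of the elements with compact support in $Q$, respectively in $\bT\times Q$. Homology commutes with increasing unions. By Proposition~\ref{prop:one}, we can therefore choose $Q$ so that $y$ comes from a class of weight one in $H_3(V_Q\rtimes N_Q)$, still called $y$, with
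\begin{equation}\label{eq:box}
(\iota_1)_*y=0\quad\text{in } H_3(L_Q).
\end{equation}
Lemma~\ref{lem:N} applies to $N_Q$ and $V_Q$, since $Q$ is a copy of $\Half$.

For each $k$, choose a line parallel to the $x_3$-axis so far from $Q$ that the $k$ images of $Q$ under the rotations of order dividing $k$ about this line are disjoint. Let $s_k\in N$ agree with the rotation by $2\pi/k$ on a solid cylinder around the line that contains these $k$ boxes. Define homomorphisms $\Delta_k,\Delta_k'\colon L_Q\to L$ by
\[
\Delta_k(g)=\prod_{j=0}^{k-1}s_k^jgs_k^{-j},\qquad \Delta'_k(g)=\prod_{j=1}^{k-1}s_k^jgs_k^{-j}.
\]
The image of $\Delta_k$ commutes with $s_k$, and the image of $\Delta_k'$ commutes with $L_Q$. By \eqref{eq:box}, the homomorphism $(\Delta_k\circ\iota_1)_k$ from $V_Q\rtimes N_Q$ to $\prod_kL$ annihilates $y$. We transform it into $\iota$ in two steps, each of which takes place in a group independent of $k$.

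\smallskip
\emph{Step 1: moving all the twisting into one box.}
Let $\langle s\rangle$ be an infinite cyclic group and let $E$ be the free $\bZ[s^{\pm1}]$-module on two generators $b,u$. Form the group
\[
P=(V_Q\otimes E)\rtimes(N_Q\times\langle s\rangle).
\]
Each $a\in E$ defines a homomorphism $j_a\colon V_Q\rtimes N_Q\to P$ by $j_a(f,g)=(f\otimes a,g)$. On classes of weight one it induces the map
\[
H_2(N_Q;V_Q)\lra H_2(N_Q\times\langle s\rangle;V_Q\otimes E)
\]
given by $f\mapsto f\otimes a$. This map is additive in $a$. It does not change when $a$ is replaced by $sa$, because a central element acts trivially on homology with coefficients. So for $a=b+(1-s)u$ we have $(j_a)_*y=(j_b)_*y$.

Define $\pi_k\colon P\to V\rtimes N$ by sending $g\in N_Q$ to $\Delta_k(g)$, sending $s$ to $s_k$, and setting
\[
\pi_k(f\otimes s^jb)=k\,s_k^jf,\qquad \pi_k(f\otimes s^ju)=\sum_{i=0}^{k-1}i\,s_k^{i+j}f.
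\]
This is a homomorphism, because $\Delta_k(g)\,s_k^jf=s_k^j(gf)$ for all $j\in\bZ$. Since $s_k^kf=f$ for $f\in V_Q$, we find
\[
\pi_k(f\otimes a)=kf+\sum_{i=1}^{k-1}s_k^if-(k-1)f=\sum_{i=0}^{k-1}s_k^if.
\]
Thus $\iota_1\pi_kj_a=\Delta_k\iota_1$. On the other hand, $\iota_1\pi_kj_b$ is the homomorphism
\[
\mu_k(f,g)=\iota_k(f,g)\,\Delta_k'(g).
\]
Applying $(\iota_1\pi_k)_k\colon P\to\prod_kL$ to the equality $(j_a)_*y=(j_b)_*y$, we conclude that $\mu=(\mu_k)_k$ annihilates $y$.

\smallskip
\emph{Step 2: removing the other boxes.}
The homomorphism $\mu$ is the composition
\[
V_Q\rtimes N_Q\xrightarrow{\ \delta\ }(V_Q\rtimes N_Q)\times N_Q\xrightarrow{\ (\iota_k\cdot\Delta_k')_k\ }\prod_kL,
\]
where $\delta(f,g)=((f,g),g)$. The classes of weight one in $H_3$ of the middle group form the space
\[
\bigoplus_{i=0}^2H_i(N_Q;V_Q)\otimes H_{2-i}(N_Q).
\]
The summands $i=0$ and $i=1$ vanish by Lemma~\ref{lem:N}. Projecting to the first factor now shows that $\delta_*y=y\times1$. Therefore $\iota_*y=\mu_*y=0$.
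\end{proof}

\section{Diffeomorphisms of balls and spheres}\label{sec:smooth}

To reach all dimensions by taking products, we work with the $4$-ball instead of its boundary.

\begin{thm}\label{thm:ball}
There are a closed connected oriented $4$-manifold $M_0$, an integer $c\neq0$ and, for each $k\geq1$, a homomorphism from $\pi_1(M_0)$ to the identity component of $\Ball_4$ with Euler number $ck$.
\end{thm}

We use the collared ball $(D,\nu)$ of \eqref{eq:body}, with $z\in\bC$ and $w\in\bR^2$. The group $\SL$ acts on the variable $w$ as in Lemma~\ref{lem:SL}. The group $C$ of compactly supported diffeomorphisms of the open unit disc acts on the variable $z$. These two subgroups of $\Diff(D,\nu)$ commute.

Choose a smooth function $\varphi$ equal to $0$ on $[0,1/3]$ and to $1$ on $[2/3,\infty)$, and define the twist $t\in C$ by
\[
t(z)=e^{2\pi i\varphi(|z|)}z.
\]

The part of $D$ where $z\neq0$ is the product of the circle of arguments of $z$ with the manifold
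\[
\{(r,w) : r>0,\ h(r)+h(|w|)\leq1\}.
\]
The latter is a half-ball without its flat face. By the uniqueness of collars, we can identify it with $\Half$ in such a way that $\nu=-\partial/\partial x_3$ near the boundary. Extending by the identity, we regard $L$ as a subgroup of $\Diff(D,\nu)$. The group $\SL$ acts on $\Half$, preserving $\nu$, and hence it acts on $V$, $N$ and $L$. The function $\varphi(r)$ is an $\SL$-invariant element of $V$, and $\iota_k(\varphi,1)=t^k$.

The action of $\SL$ on $\Half$ does not have compact support. The next lemma allows us to apply Theorem~\ref{thm:uniform} all the same.

\begin{lem}\label{lem:localise}
The map $H_2(N;V)\to H_2(N\rtimes\SL;V)$ is surjective.
\end{lem}

\begin{proof}
We claim that each $\gamma\in\SL$ agrees with an element of $N$ on any given compact subset of $\Half$. A path from the identity to $\gamma$ is generated by a time-dependent vector field on $\Half$. Near the boundary, this field is independent of $x_3$ and has no $x_3$-component. Multiply it by a function in $V$ that equals $1$ near the track of the compact set. The resulting flow lies in $N$, which proves the claim.

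A chain of $N$ with coefficients in $V$ involves only a compact subset of $\Half$, and $N$ acts trivially on $H_\bullet(N;V)$. So the claim implies that $\SL$ acts trivially on $H_\bullet(N;V)$. In the Hochschild--Serre spectral sequence we now have
\[
E^2_{1,1}=H_1(\SL)\otimes H_1(N;V)=0,
\]
because $\SL$ is perfect. We also have $E^2_{2,0}=0$ by Lemma~\ref{lem:N}. Only $E^2_{0,2}$ remains in total degree two.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ball}]
Consider the groups
\[
G_1=\Big(\prod_{k\geq1}L\Big)\rtimes\SL,\qquad G_2=\Big(\prod_{k\geq1}C\Big)\times\SL.
\]
Both contain $A=\bZ\times\SL$, where the generator of $\bZ$ is the sequence $(t^k)_k$. Let $G=G_1*_AG_2$. Projecting to the $k$th coordinates defines a homomorphism
\[
\rho_k\colon G\lra\Diff(D,\nu).
\]
It has values in the identity component, since $L$, $C$ and $\SL$ are connected.

Choose $\alpha\in H_2(\SL)$ with $\langle e_2,\alpha\rangle\neq0$, for instance the fundamental class of $\Lambda$. Put $\beta=[1]\times\alpha\in H_3(A)$, where $[1]$ generates $H_1(\bZ)$. We show that $\beta$ vanishes in both $G_1$ and $G_2$.

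Each $t^k$ is a product of two commutators in $C$, by Theorem~\ref{thm:classical}. So $(t^k)_k$ is a product of two commutators in $\prod_kC$. Hence $\beta$ vanishes in $H_3(G_2)$.

The inclusion of $A$ into $G_1$ factors as
\[
A\lra V\rtimes(N\rtimes\SL)\lra G_1,
\]
where the first map sends the generator of $\bZ$ to $\varphi$ and the second extends $\iota$. The image of $\beta$ in the middle group has weight one, since replacing $\varphi$ by $2\varphi$ doubles it. By Lemmas~\ref{lem:weight} and~\ref{lem:localise}, it comes from a class of weight one in $H_3(V\rtimes N)$. By Theorem~\ref{thm:uniform}, it vanishes in $H_3(G_1)$.

The Mayer--Vietoris sequence therefore provides a class $Y\in H_4(G)$ with boundary $\beta$. We claim that
\begin{equation}\label{eq:value}
\langle\rho_k^*\Euler,Y\rangle=\pm k\,\langle e_2,\alpha\rangle,
\end{equation}
with a sign independent of $k$.

Realise $BG$ as the union of $BG_1$, $BG_2$ and the cylinder $BA\times[0,1]$, with $BA=S^1\times B\SL$. We construct a section of the flat $D$-bundle with holonomy $\rho_k$. The group $G_1$ fixes the point $(z,w)=(0,0)$, and $G_2$ fixes the point $(1,0)$. We use these points over $BG_1$ and $BG_2$. In both cases the derivative at the fixed point is the identity on $\bC$ and the standard representation of $\SL$ on $\bR^2$.

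The group $A$ preserves the disc $\{|z|\leq1,\ w=0\}$, and along this disc its derivative in the $w$-direction is again the standard representation. The associated disc bundle over $BA\times[0,1]$ is pulled back from $S^1\times[0,1]$, where it is given by the mapping torus of $t^k$. We join the sections $z=0$ and $z=1$ by a section of this disc bundle defined over $S^1\times[0,1]$.

Along the resulting section, the vertical tangent bundle splits as a sum $\lambda\oplus\xi$ of plane bundles. Here $\xi$ is the flat bundle given by the projection $G\to\SL$, and $\lambda$ is the tangent bundle in the $z$-direction. The bundle $\lambda$ is trivialised over $BG_1$ and over $BG_2$, and over the cylinder it is pulled back from $S^1\times[0,1]$.

The isotopy $z\mapsto e^{2\pi i\,sk\varphi(|z|)}z$, for $s\in[0,1]$, trivialises the mapping torus of $t^k$. Its derivative is constant at $z=0$ and makes $k$ turns at $z=1$. So the Euler number of $\lambda$ on $S^1\times[0,1]$, relative to the two ends, is $\pm k$. In other words, the Euler class of $\lambda$ is $\pm k$ times the Mayer--Vietoris coboundary of the class $\vartheta\in H^1(A)$ dual to $[1]$. It follows that
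\[
\langle\rho_k^*\Euler,Y\rangle=\pm k\,\langle\vartheta\,e_2,\beta\rangle=\pm k\,\langle e_2,\alpha\rangle,
\]
which is \eqref{eq:value}.

Finally, represent a positive multiple of $Y$ by a map from a closed connected oriented $4$-manifold $M_0$ to $BG$. Composing $\pi_1(M_0)\to G$ with the $\rho_k$ gives the required homomorphisms.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\Sigma_2$ be a closed surface of genus two. By Milnor \cite{Milnor}, there is a homomorphism $\pi_1(\Sigma_2)\to\SL$ with Euler number $1$. Combine $n-2$ copies of it with the homomorphisms of Theorem~\ref{thm:ball}, using Lemmas~\ref{lem:product} and~\ref{lem:SL}, and restrict to the boundary sphere. We obtain homomorphisms
\[
\pi_1\big(M_0\times\Sigma_2^{\,n-2}\big)\lra\Diff_\circ(S^{2n-1})
\]
with Euler number $ck$, for every $k\geq1$. Conjugating by a reflection changes the sign, and the trivial homomorphism gives $0$. Thus all multiples of $c$ occur.

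The product $\Sigma_2^{\,n}$ carries a flat linear $S^{2n-1}$-bundle with Euler number $1$. Let $M$ be the connected sum of $M_0\times\Sigma_2^{\,n-2}$ with $|c|-1$ copies of $\Sigma_2^{\,n}$. On each of these copies we use either the linear bundle or the trivial one. In this way every integer occurs over $M$.
\end{proof}

\section{Further comments and questions}

\subsection{The base}
By Hirsch--Thurston \cite{HT}, the manifolds of Theorems~\ref{thm:main} and~\ref{thm:explicit} must have non-amenable fundamental group. On the other hand, unboundedness of the Euler numbers persists after pulling back by a map of non-zero degree. Gaifullin \cite{Gaifullin} proved that every closed oriented $4$-manifold receives such a map from a closed hyperbolic manifold. Hence there is a closed \emph{hyperbolic} $4$-manifold carrying smooth flat $S^3$-bundles with unbounded Euler number. For comparison, the flat linear bundles over it have Euler number bounded by a constant times its volume.

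\subsection{Bounded cohomology}
A bounded class takes bounded values on a fixed manifold. So Theorems~\ref{thm:main} and~\ref{thm:universal} imply that $\Euler$ is unbounded on $\Diff_\circ(S^{2n-1})$ for $n\geq2$, and that $\Pont_1$ is unbounded on $\Homeo_\circ(S^3)$. Our proofs do not use \cite[Thm.~1.8]{MN}.

This independence is useful, because one step in the proof of that theorem, in the version that we have seen, needs repair. It asserts that $H^2(B\Diff_{c,\circ}(P)^\tau;\bR)=0$, where $P$ is the complement of three disjoint closed balls in $S^3$. By Hatcher's theorem, however, $B\Diff_c(P)^\tau$ is equivalent to the space of orientation-preserving embeddings of two balls in $\bR^3$, and hence to $S^2\times\SO(3)\times\SO(3)$. Its universal cover $B\Diff_{c,\circ}(P)^\tau$ thus has one-dimensional second cohomology.

\subsection{Questions}
We have not computed any new bounded cohomology group. In particular, the bounded cohomology of $\Homeo_\circ(S^2)$ above degree three, about which \cite[Question~7.3]{MN} asks, is not determined here. Our methods also leave open the smooth analogue of Theorem~\ref{thm:universal}(ii) for Pontryagin numbers.

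\begin{quest}
Is there a closed $4$-manifold carrying smooth flat $S^2$-bundles or $S^3$-bundles with unbounded Pontryagin number?
\end{quest}

The proof of Theorem~\ref{thm:main} relies on compact supports throughout, whereas the actions of Theorem~\ref{thm:explicit} are analytic only on a dense open set.

\begin{quest}
Are the Euler numbers of real-analytic flat $S^3$-bundles over a fixed closed $4$-manifold bounded?
\end{quest}

\end{document}
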